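# The chemical distance exponent of critical planar percolation is less than 1.22

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n$ be the chemical distance from the origin to the boundary of a box of radius $n$ in critical planar percolation. The best known upper bound on its conditional mean is $n^{4/3-\delta}$, with an unspecified $\delta>0$. We prove the bound $Cn^{1.22}$. It holds in every $L^m$, and even for the largest intrinsic diameter of a cluster in the box. Since $1.22<5/4$, the chemical distance between two fixed connected vertices has finite mean, which answers a question of Damron, Hanson and Sosoe. The short paths are built by alternately taking rightmost and leftmost open paths. Conformal welding of quantum disks reduces their dimension bound to an estimate for an explicit integral operator.

## 1. Introduction

We consider critical site percolation on the triangular lattice $\mathbb T$ and critical bond percolation on $\mathbb Z^2$. In both cases vertices are indexed by $\mathbb Z^2$, and we write $B(x,r)=x+[-r,r]^2$ and $B_n=B(0,n)$. Conformal notions refer to the regular embedding of the lattice. In the bond model, closed paths are dual paths.

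### Previous results

Let $S_n$ be the length of the shortest open path from $0$ to $\partial B_n$. Let $\pi_3$ and $\pi_4$ be the polychromatic three-arm and alternating four-arm probabilities. On $\mathbb T$, Smirnov and Werner [SW] proved
$$\pi_3(n)=n^{-2/3+o(1)},\qquad \pi_4(n)=n^{-5/4+o(1)}.\tag{1}$$

The lowest crossing of $B_n$ has mean length of order $n^2\pi_3(n)$ [MZ]. Damron, Hanson and Sosoe [DHS2] showed that the shortest crossing is shorter by a small power of $n$. Sosoe and Reeves [SR] proved the radial version on $\mathbb Z^2$:
$$\mathbb E[S_n\mid 0\leftrightarrow\partial B_n]\le Cn^{2-\delta}\pi_3(n)\quad\text{for some }\delta>0.\tag{2}$$

On $\mathbb T$, Đanković, Markering, Miller and Yuan [DMMY] proved that the intrinsic metric has a scaling limit, and that crossing and radial distances are $n^{d_{\min}+o(1)}$ for some exponent $d_{\min}$. The best bounds I know of are $1<d_{\min}<4/3$, from [AB] and [DHS2], with no explicit gap on either side. Simulations give $d_{\min}\approx1.1308$ [ZYDZ].

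In [DHS1] it is shown that the chemical distance between two connected neighbours has infinite second moment. Finiteness of the mean is left open there.

### New results

Let $X_n$ be the largest graph diameter of an open cluster of the configuration restricted to $B_n$.

**Theorem 1.** *For every $\zeta>1.2193$ and $m\ge1$ there is a constant $C$ such that $\|X_n\|_{L^m}\le Cn^{\zeta}$ for all $n\ge1$.*

**Corollary 2.**

*(a) For every $m\ge 1$,*
$$\mathbb E[S_n^m\mid 0\leftrightarrow\partial B_n]^{1/m}\le C_m\,n^{1.22}.$$
*The same bound holds for the shortest left–right crossing of $B_n$, given that one exists. On $\mathbb T$, $d_{\min}\le1.2193$.*

*(b) On $\mathbb T$, inequality (2) holds with $\delta=1/9$, and for all vertices $x,y$,*
$$\mathbb E\big[\operatorname{dist}_{\rm chem}(x,y)^{1.02}\,\big|\,x\leftrightarrow y\big]<\infty .$$
*Both statements also hold on $\mathbb Z^2$, given the values (1) there.*

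### Inputs

A *marked domain* $(D,a,b)$ is a Jordan domain with two distinct boundary points. Its left and right boundary arcs, seen when travelling from $a$ to $b$, are $L_D$ and $R_D$. Marked domains converge if both arcs converge uniformly as curves. A *lattice domain* is bounded by a simple lattice cycle with two marked vertices. Its exploration path is the interface obtained by declaring $L_D$ open and the rest of the boundary closed.

**(H)** If rescaled lattice domains converge to a marked domain, their exploration paths converge in law, as curves, to chordal $\mathrm{SLE}_6$.

On $\mathbb T$, (H) is due to Smirnov [S] and Camia–Newman [CN2]. On $\mathbb Z^2$, it is the case $q=1$ of the main theorem of the recent preprint [O]. **The results on $\mathbb Z^2$ depend on that preprint through (H). The results on $\mathbb T$ use only published work.**

We also use RSW, the BK inequality, and the following bounds for arms between radii $r<R$. They are known on both lattices without (H); see [N] and [SS, Appendix B].

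* Four alternating arms have probability at most $Cr/R$.
* Three alternating arms in a half-plane have probability at most $C(r/R)^2$.
* Six arms with colours open, closed, open, open, closed, open have probability at most $C(r/R)^{2+c}$.

### Method

Take the rightmost open path in a domain whose left arc is open. It cuts off a chain of unexplored pockets along that arc. In each pocket, repeat the operation with the two sides exchanged, and continue alternately. We show that the limiting path has dimension at most $1.2193$ (Sections 2–4). A multiscale argument then gives the bound on lattice lengths (Sections 5–6).

Iterated explorations go back to [CN1]. Passing from quantum to Euclidean exponents is the KPZ idea [DS]. It was used for the backbone exponent in [NQSZ] and, with a different integral operator, for monochromatic arm exponents in [C]. Upgrading distance quantiles to strong tail bounds by spatial independence, as in Lemma 9, is also done in [DMMY].

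Throughout,
$$\gamma=\sqrt{8/3},\qquad Q=\frac\gamma2+\frac2\gamma,\qquad q=0.89,\qquad \alpha=\frac{q\gamma}2,$$
$$\beta=\frac{2q-1}3=0.26,\qquad d=\alpha Q-\frac{\alpha^2}2=\frac{q(5-q)}3=1.2193 .$$

## 2. The alternating construction

Let $\mathcal S=\mathbb R\times(0,\pi)$ and $y(w)=\operatorname{dist}(w,\partial\mathcal S)$. For each marked domain $D$, fix a conformal map $\varphi_D:\mathcal S\to D$ sending $-\infty,+\infty$ to $a,b$. Let $\eta_D$ be the left boundary of an $\mathrm{SLE}_6$ from $a$ to $b$ in $D$. We use two known facts.

* **Duality** [MS, Theorem 1.4]. Run from $b$ to $a$, the curve $\eta_D$ is an $\mathrm{SLE}_{8/3}$ with two force points next to its starting point. Their weights are $-4/3$ on the side of $L_D$ and $-2/3$ on the side of $R_D$. The curve is simple and meets $R_D$ only at $a,b$. The contact set $Z_D=\eta_D\cap L_D$ contains no arc and accumulates at $a$ and $b$.
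* **Boundary estimate** [AK]. An $\mathrm{SLE}_6$ in $(\mathcal S,-\infty,+\infty)$ comes within distance $r$ of a given point of $\partial\mathcal S$ with probability at most $Cr^{1/3}$.

The *children* of $D$ are the components of $D\setminus\eta_D$ between $\eta_D$ and $L_D$. Each is bounded by an excursion of $\eta_D$ and a subarc of $L_D$. Mark a child at the two endpoints of this excursion, **in the order that makes the excursion its left arc**. This reverses the direction of travel.

Start from a marked domain $D_0$ and iterate, using conditionally independent curves in the children. This produces a tree of domains. The main estimate is the following.

**Proposition 3.** *For every compact $K\subset D_0$,*
$$\mathbb E\sum_{D}\int_{\mathcal S}y(w)^{-7/4}\big(y(w)|\varphi_D'(w)|\big)^d\,\mathbf 1_{\{\varphi_D(w)\in K\}}\,dw<\infty,$$
*where the sum runs over the whole tree and $dw$ is area.*

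We prove it in Section 4. Here we draw its geometric consequence.

Label the children of each domain by positive integers, in the order in which they are hit by an independent i.i.d. sequence of uniform points of $D_0$. Using a fixed enumeration of the finite words of labels, list the tree as $D^{(1)}=D_0,D^{(2)},\dots$, with parents before children. Put $P_0=L_{D_0}$. Obtain the path $P_m$ from $P_{m-1}$ by replacing its subarc $L_{D^{(m)}}$ with $\eta_{D^{(m)}}$.

The *$d$-content* of a set is the infimum of $\sum r_i^d$ over its covers by open balls of radii $r_i$.

**Proposition 4.** *Suppose $\partial D_0$ is a polygon. Almost surely, the $d$-content of $P_m$ tends to $0$.*

*Proof.* Call a domain *pending* at step $m$ if its parent is among $D^{(1)},\dots,D^{(m)}$ but it is not. Let $E_m$ be the union of $P_m$ and the closures of the pending domains.

The sets $E_m$ decrease. They are compact, because pending domains touch $P_m$ and only finitely many of them exceed any given diameter. Hence any open cover of $E=\bigcap_mE_m$ covers $E_m$ for all large $m$. It suffices to show that $E\cap D_0$ has zero $d$-dimensional Hausdorff measure.

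Suppose $z\in E$ lies in no contact set. Closures of distinct children of $D$ meet only in $Z_D$. So $z$ lies in the closure of every domain of some infinite branch $D_0\supset D_1\supset\cdots$. Since $\eta_{D_{k+1}}$ meets $R_{D_{k+1}}$ only at its endpoints, we have $\overline{D_{k+2}}\subset D_k\cup Z_{D_{k+1}}$. Thus $z\in D_k$ for all $k$. We therefore have to cover the contact points and the points lying in an infinite branch.

Call $w\in\mathcal S$ *active for $D$* if $\varphi_D^{-1}(\eta_D)$ meets the disc of radius $4y(w)$ about $w$. Fix a Whitney decomposition of $\mathcal S$. A Whitney square $W$ is active if it contains an active point. Put $y_W=\operatorname{diam}W$ and $r_{D,W}=\operatorname{diam}\varphi_D(W)$.

Given $D$, the square $W$ is active with probability at most $Cy_W^{1/3}$. By Koebe distortion, $r_{D,W}\asymp y(w)|\varphi_D'(w)|$ for $w\in W$. Also, $\varphi_D(W)$ has bounded hyperbolic diameter in $D$, and hence in $D_0$. Proposition 3 therefore gives, almost surely for every compact $K\subset D_0$,
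$$\sum_D\ \sum_{W\text{ active},\ \varphi_D(W)\cap K\ne\emptyset}y_W^{-1/12}\,r_{D,W}^d<\infty.\tag{3}$$
It remains to show that each $z\in E\cap\operatorname{int}K$, apart from the countably many marked points, is within distance $Cr_{D,W}$ of $\varphi_D(W)$ for infinitely many terms of (3).

*Contact points.* Let $z=\varphi_D(x)\in Z_D$, with $x$ on the upper side of $\mathcal S$. The points $w_j=x-i2^{-j}$ are active. Put $\rho_j=2^{-j}|\varphi_D'(w_j)|$. By (3), $2^{j/12}\rho_j^d\to0$. So infinitely many terms of this sequence are at least as large as all later terms. For each such $j$,
$$|z-\varphi_D(w_j)|\le C\sum_{l\ge j}\rho_l\le C'\rho_j .$$

*Points in an infinite branch.* Suppose $w=\varphi_{D_k}^{-1}(z)$ is not active for $D_k$. Then the part of $\mathcal S$ within distance $4y(w)$ of $w$ lies in $\varphi_{D_k}^{-1}(D_{k+1})$. In particular it does not reach the lower side of $\mathcal S$. This has two consequences.

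1. The harmonic measure of $L_{D_k}$ from $z$ in $D_k$ exceeds $1/2$.
2. Brownian motion from $w$ hits the upper side before leaving that disc with probability at least $1-\frac4\pi\arctan\frac13>\frac12$. So the harmonic measure of $R_{D_{k+1}}$ from $z$ in $D_{k+1}$ exceeds $1/2$.

Statement 2 for $k$ contradicts statement 1 for $k+1$. So the preimage of $z$ is active in at least one of any two consecutive generations. ∎

## 3. An integral operator

For nonnegative functions on $(0,\infty)$, define
$$(\mathcal Kf)(v)=\frac{\sqrt3}{2\pi}\int_0^\infty u^{\beta-1}\,\omega(u)\,\frac{f(u)}{1+uv}\,du,\qquad \omega(u)=\Big(\frac{1-u^{2/3}}{1-u}\Big)^2,$$
with $\omega(1)=4/9$.

**Lemma 5.** *There is $\lambda<1$ such that $\sup_v(\mathcal K^k1)(v)\le C\lambda^k$ for all $k$.*

*Proof.* In logarithmic coordinates, $\mathcal Kf(x')=\int\mu(x)\chi(x+x')f(x)\,dx$, where
$$\chi(x)=\frac1{1+e^x},\qquad\mu(x)=\frac{\sqrt3}{2\pi}\,e^{(\beta-1/3)x}\,\frac{\sinh^2(x/3)}{\sinh^2(x/2)} .$$

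*A quadrature bound.* For real $x',x''$ let $F(x)=\mu(x)\chi(x+x')\chi(x+x'')$. This function is analytic in $|\operatorname{Im}x|<\pi$ and decays exponentially in every smaller strip. Put $\tau=3\pi/4$. For real $x$ we have $|\chi(x\pm i\tau)|\le\chi(x)/\cos(3\pi/8)$. Using $t^{-2}-\frac13\le\sinh^{-2}t\le t^{-2}$, we also have
$$\frac{|\mu(x\pm i\tau)|}{\mu(x)}=\frac{1+\frac12\sinh^{-2}(x/3)}{1+\sin^2(3\pi/8)\sinh^{-2}(x/2)}\le\frac{1+4.5x^{-2}}{0.715+3.41x^{-2}}\le1.4 .$$
Hence $|F(x\pm i\tau)|\le10F(x)$.

Let $\Delta=\log5$. Poisson summation, with the Fourier integrals shifted to $\operatorname{Im}x=\pm\tau$, gives
$$\Big|\Delta\sum_{j\in\mathbb Z}F(j\Delta)-\int F\Big|\le\frac{20}{e^{2\pi\tau/\Delta}-1}\int F\le0.003\int F.\tag{4}$$
The same holds with the factor $\chi(x+x'')$ omitted.

*A test function.* Take $g_j$ from the table below, with $g_j=1$ for $j\le-5$ and $g_j=0.15$ for $j\ge5$. Put
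$$a_j=\Delta\mu(j\Delta)g_j=\frac{\sqrt3\log5}{2\pi}\,5^{0.26j}\,\omega(5^j)\,g_j,\qquad G(x)=\sum_ja_j\,\chi(x+j\Delta).$$
Thus $G(i\Delta)=\sum_ja_j/(1+5^{i+j})$ for $i\in\mathbb Z$. Since $\omega(u)\le\min(1,u^{-2/3})$,
$$a_j\le0.4437\,(0.6581)^{|j|}\quad(j\le-6),\qquad a_j\le0.0666\,(0.52)^j\quad(j\ge6).$$
Direct evaluation, using these two geometric bounds for the tails, gives:

| $j$ | $g_j$ | $a_j\le$ | $G(j\Delta)\le$ |
|---:|---:|---:|---:|
| −5 | 1.00 | 0.0543 | 0.993 |
| −4 | 0.99 | 0.0804 | 0.980 |
| −3 | 0.97 | 0.1149 | 0.961 |
| −2 | 0.93 | 0.1512 | 0.921 |
| −1 | 0.86 | 0.1699 | 0.847 |
| 0 | 0.74 | 0.1460 | 0.733 |
| 1 | 0.60 | 0.0936 | 0.591 |
| 2 | 0.45 | 0.0457 | 0.444 |
| 3 | 0.32 | 0.0187 | 0.316 |
| 4 | 0.22 | 0.0070 | 0.217 |
| 5 | 0.15 | 0.0026 | 0.146 |

Moreover, $G$ is decreasing and $G\le\sum_ja_j\le0.1055+0.8843+0.0028<0.993$. Therefore $G(j\Delta)\le0.993\,g_j$ for every $j\in\mathbb Z$.

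Applying (4) to each summand of $G$, we obtain for every real $x$
$$\mathcal KG(x)\le\frac1{0.997}\sum_j\Delta\mu(j\Delta)\,G(j\Delta)\,\chi(x+j\Delta)\le\frac{0.993}{0.997}\,G(x).$$
Since $g_j\ge0.15$, (4) also gives $\mathcal K1\le7G$. As $G\le1$, the lemma follows. ∎

## 4. Proof of Proposition 3

### 4.1 Quantum disks

A quantum surface is a pair (domain, field), modulo the coordinate change $h\mapsto h\circ\varphi+Q\log|\varphi'|$. For a surface with two marked boundary points, write $\ell$ and $r$ for the quantum lengths of its left and right arcs. Let $\mathcal M_W$ be the infinite measure on two-pointed quantum disks of weight $W$, and put $\mathcal M=\mathcal M_2$.

We use the following definitions and results of Ang, Holden and Sun [AHS], specialised to $\gamma^2=8/3$.

**(Q1)** (Definition 2.1.) A sample of $\mathcal M$ is $(\mathcal S,\,Y_{\operatorname{Re}w}+h^\dagger(w)+c)$, with three independent ingredients:

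* $(Y_t)_{t\ge0}$ and $(Y_{-t})_{t\ge0}$ are independent Brownian motions of variance $2t$ and drift $-\gamma/4$, conditioned to stay negative;
* $h^\dagger$ is the part of a free-boundary Gaussian free field with mean zero on vertical segments;
* $c$ has density proportional to $e^{-\gamma c/4}$.

In particular, $\mathcal M$ is invariant under exchanging the marked points, which exchanges $\ell$ and $r$.

**(Q2)** (Section 2.4.) Up to a constant factor, $\mathcal M_{2/3}$ is obtained as follows. Sample $T$ from Lebesgue measure on $(0,\infty)$. Then concatenate the disks of a Poisson process of intensity $\mathrm{Leb}_{[0,T]}\otimes\mathcal M$. Boundary lengths add.

**(Q3)** (Section 7.) Up to constants, the densities of $(\ell,r)$ under $\mathcal M$ and $\mathcal M_{4/3}$ are, respectively,
$$(\ell+r)^{-5/2}\qquad\text{and}\qquad\frac{(\ell r)^{1/2}}{(\ell^{3/2}+r^{3/2})^2}.$$

**(Q4)** (Theorem 2.2, with the duality of Section 2.) Cut a sample of $\mathcal M$ along an independent curve $\eta_D$. The surfaces to the left and right of the curve have joint law
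$$C\int_0^\infty\mathcal M_{2/3}(r=z)\times\mathcal M_{4/3}(\ell=z)\,dz,$$
where the parentheses denote disintegration over the indicated length.

### 4.2 One step of the construction

Put $\Psi(s,x)=(s^{3/2}-x^{3/2})/(s-x)$. Let $\mathcal D_i$ be the disks to the left of the curve in (Q4), for now marked in the direction of their parent. We claim that for measurable $F\ge0$, $s\ge0$ and $t>0$,
$$\mathcal M\Big[e^{-s\ell-tr}\sum_iF(\mathcal D_i)\Big]=\frac{3\sqrt3}{4\pi}\int_0^\infty\frac{\mathcal M[e^{-s\ell-xr}F]}{\Psi(s,x)^2}\,\frac{x^{3/2}}{x^{3/2}+t^{3/2}}\,dx.\tag{5}$$
The left side includes the average over the curve.

First integrate out the right-hand surface. The substitution $r=zx/t$ and an integration by parts give
$$\int_0^\infty e^{-tr}\frac{(zr)^{1/2}}{(z^{3/2}+r^{3/2})^2}\,dr=\frac23\int_0^\infty e^{-xz}\frac{x^{3/2}}{x^{3/2}+t^{3/2}}\,dx.$$
Next, (Q3) gives
$$\mathcal M[1-e^{-s\ell-xr}]=C\int_0^1\big(su+x(1-u)\big)^{1/2}du=C'\Psi(s,x).$$
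By (Q2) and the Mecke formula,
$$\mathcal M_{2/3}\Big[e^{-s\ell-xr}\sum_iF(\mathcal D_i)\Big]=C\,\mathcal M[e^{-s\ell-xr}F]\int_0^\infty Te^{-C'T\Psi(s,x)}\,dT.$$
Together with (Q4), this proves (5) up to a constant factor $c_0$ that does not depend on $F,s,t$.

To find $c_0$, take $F=\ell$, $s=0$ and $t=1$. Then $\sum_iF(\mathcal D_i)=\ell$, and $\mathcal M[\ell e^{-xr}]=Cx^{-1/2}$ by (Q3). Hence
$$1=c_0\int_0^\infty\frac{dx}{1+x^{3/2}}=c_0\,\frac{4\pi}{3\sqrt3},$$
which proves (5).

### 4.3 A functional of degree $q$

For a two-pointed surface embedded as $(\mathcal S,h,-\infty,+\infty)$, let $\bar h(w)$ be the average of $h$ on the circle of radius $y(w)/2$ about $w$. Put
$$U=\int_{\mathcal S}y(w)^{\alpha Q-7/4}\,e^{\alpha\bar h(w)}\,dw .$$
Two such embeddings differ by a horizontal translation, so $U$ is a function of the surface. Adding a constant to $h$ multiplies lengths by some factor $\Lambda$ and multiplies $U$ by $\Lambda^q$.

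In (Q1), the variable $\Lambda=e^{\gamma c/2}$ has density proportional to $\Lambda^{-3/2}$. So for any $F\ge0$ that scales like $U$,
$$\mathcal M[Fe^{-s\ell-tr}]=C\,\mathbb E_0\big[F\,(s\ell+tr)^{1/2-q}\big],\tag{6}$$
where $\mathbb E_0$ is expectation for the field $Y+h^\dagger$.

We claim that
$$\mathcal M[Ue^{-\ell}]<\infty.\tag{7}$$
Three standard facts are needed.

* Under $\mathbb E_0$, the length $\ell$ has all negative moments. Indeed, it is at least $\exp(\frac\gamma2\min_{[0,1]}Y)$ times the multiplicative chaos mass of a unit boundary interval for $h^\dagger$. The minimum has Gaussian tails, and the chaos mass has all negative moments [RV].
* For each $p>0$, $\mathbb E_0e^{pY_t}\le e^{-c_p|t|}$ with $c_p>0$. This holds because $Y\le0$ and $Y$ is stochastically below the unconditioned drifted Brownian motion.
* The circle average of $h^\dagger$ at $w$ has variance at most $2\log(1/y(w))+C$.

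By Hölder's inequality, for every $p>1$,
$$\mathbb E_0\big[e^{\alpha\bar h(w)}\ell^{1/2-q}\big]\le C_p\,e^{-c|\operatorname{Re}w|}\,y(w)^{-p\alpha^2}.$$
Since $\alpha Q-7/4-\alpha^2>-0.8$, integrating over $w$ with $p$ close to $1$ proves (7).

### 4.4 Iteration

Run the alternating construction on a sample of $\mathcal M$, independently of the field. Let $F_k$ be the sum of $U$ over the domains of generation $k$, averaged over the curves. Put
$$f_k(s,t)=\mathcal M[F_ke^{-s\ell-tr}].$$
By (6), $f_k$ is homogeneous of degree $1/2-q$.

The marked points of a child are exchanged relative to those of $\mathcal D_i$. By (5) and the symmetry in (Q1),
$$f_{k+1}(s,t)=\frac{3\sqrt3}{4\pi}\int_0^\infty\frac{f_k(x,s)}{\Psi(s,x)^2}\,\frac{x^{3/2}}{x^{3/2}+t^{3/2}}\,dx .$$
Let $\psi_k(v)=f_k(1,v^{2/3})$. Take $s=1$ and $t=v^{2/3}$, and substitute $x=u^{-2/3}$. Then
$$f_k(x,1)=u^\beta\psi_k(u),\qquad\Psi(1,x)^{-2}=u^{2/3}\omega(u),$$
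$$\frac{x^{3/2}}{x^{3/2}+v}=\frac1{1+uv},\qquad|dx|=\tfrac23u^{-5/3}du.$$
Therefore $\psi_{k+1}=\mathcal K\psi_k$. The function $\psi_0$ is bounded by (7). Lemma 5 now gives
$$\sum_kf_k(1,1)<\infty.\tag{8}$$

### 4.5 Return to Euclidean size

Conformal maps have bounded distortion on compact sets. So it suffices to prove Proposition 3 with $D_0=\mathcal S$, carrying the field of (Q1).

Condition on all the curves. Fix a domain $D$ of the tree and a point $w$ with $\varphi_D(w)\in K$, and put $\varrho=y(w)|\varphi_D'(w)|$. The circle average appearing in $U(D)$ equals
$$(h,\nu)+Q\log|\varphi_D'(w)|,$$
where $\nu$ is the image under $\varphi_D$ of the uniform measure on the circle. The support of $\nu$ has diameter at most $C\varrho$. It lies in a compact set $K'\subset\mathcal S$ that depends only on $K$.

The covariance of $h^\dagger$ is $-\log|z-z'|+O(1)$ on $K'\times K'$, so $\operatorname{Var}(h^\dagger,\nu)\ge\log(1/\varrho)-C$. The covariance is bounded on $K'\times\partial\mathcal S$. So tilting by $e^{\alpha(h^\dagger,\nu)}$ shifts the field by a function that is uniformly bounded on $\partial\mathcal S$, and changes $\ell+r$ by at most a constant factor. By the Cameron–Martin formula,
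$$\mathbb E_0\big[e^{\alpha(h,\nu)}(\ell+r)^{1/2-q}\big]\ge c\,\varrho^{-\alpha^2/2}\,\mathbb E_0\big[e^{\alpha\min_{K'}Y}(\ell+r)^{1/2-q}\big]\ge c_K\,\varrho^{-\alpha^2/2}.$$

By (6), the pair $(D,w)$ thus contributes at least
$$c_K\,y(w)^{-7/4}\varrho^{\alpha Q-\alpha^2/2}=c_K\,y(w)^{-7/4}\varrho^d$$
to $f_k(1,1)$, where $k$ is the generation of $D$. Integrate over $w$, sum over $D$, average over the curves, and apply (8). This proves Proposition 3. ∎

## 5. Lattice paths of small content

In a lattice domain, with the boundary conditions of (H), let $\eta$ be the rightmost simple open path from $a$ to $b$. It is the loop erasure of the open walk along the left side of the exploration path. Its excursions from the left arc define children, marked as in Section 2. Because $\eta$ is extremal, the configurations strictly inside the children are, given $\eta$, independent critical percolations.

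**Lemma 6.** *Let rescaled lattice domains $D^n$ converge to $D$. There is a coupling in which, in probability, $\eta^n\to\eta_D$ as curves and each child of $D$ is the limit of a child of $D^n$.*

*Proof.* The argument is in the spirit of [CN1]. Let $\xi^n$ be the exploration path. Erasing loops does not worsen a modulus of continuity, if the new path waits during the erased loops. So $(\xi^n,\eta^n)$ is tight. Realise a subsequential limit $(\xi,\tilde\eta)$ as an almost sure limit. By (H), $\xi$ is an $\mathrm{SLE}_6$. Let $\eta_D$ be its left boundary.

*The curve $\tilde\eta$ contains $\eta_D$.* A point $z$ of a child is joined to $L_D$ by a path avoiding $\xi$. So $z$ is to the left of $\eta^n$ for large $n$, whereas $\xi^n$ is to the right of $\eta^n$. Every point of $\eta_D\cap D$ lies on $\xi$ and is a limit of such points $z$. It therefore lies on $\tilde\eta$. Such points are dense in $\eta_D$.

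*The curve $\tilde\eta$ is simple.* An interior double point forces four crossings by $\eta^n$ of an annulus with fixed outer radius and arbitrarily small inner radius $\varepsilon$. Two sectors between crossings lie to the right of $\eta^n$. By extremality, each contains a closed crossing. The six-arm bound, summed over $O(\varepsilon^{-2})$ centres, excludes this.

A boundary double point of $\tilde\eta$ would be a boundary double point of $\xi$. But $\mathrm{SLE}_6$ has none. By conformal invariance it suffices to check this in a box. There, such a point forces three alternating half-plane arms, which are excluded by a sum over $O(\varepsilon^{-1})$ centres.

It follows that $\tilde\eta=\eta_D$.

*Contacts converge.* Let $I$ be a compact subarc of $L_D\setminus\{a,b\}$, and let $I^n\subset L_{D^n}$ approximate it. Take $2\varepsilon<r<\frac12\operatorname{dist}(I,R_D)$. Stop $\xi^n$ when it first comes within $\varepsilon$ of $I^n$, say of the point $x$. A segment towards $x$ joins the tip to $L_{D^n}$ in the unexplored domain.

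Complete the unexplored configuration independently to the whole plane. By RSW, with probability at least $1-C(\varepsilon/r)^c$ there is a closed circuit about $x$ between radii $2\varepsilon$ and $r$. Some arc of this circuit separates the segment from $b$ in the unexplored domain. That arc joins the closed boundary to $L_{D^n}$, so it forces $\eta^n$ to touch $L_{D^n}$ within distance $r$ of $x$.

Let $n\to\infty$, then $\varepsilon\to0$, then $r\to0$, and use a countable basis of arcs $I$. We find that every point of $Z_D$ is approximated by points of $\eta^n\cap L_{D^n}$. On the other hand, compact parts of the interior of an excursion of $\eta_D$ stay away from $\partial D$. Since $\eta_D$ and $L_D$ are simple, both boundary arcs of each child converge. ∎

For a finite set $A$ of vertices, let
$$H(A)=\min\Big\{\sum_ir_i^d:\ A\subset\bigcup_iB(x_i,r_i),\ x_i\in\mathbb Z^2,\ r_i\in\{1,2,\dots\}\Big\}.$$
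This is monotone and subadditive, and $H(A)\le C(1+\operatorname{diam}A)^d$.

**Lemma 7.** *Let $D^n$ be marked lattice rectangles such that $D^n/n$ converges to a marked domain, and let $\varepsilon>0$. With probability tending to $1$, the endpoints of each excursion of $\eta^n$ are joined in $\overline{D^n}$ by a path $P$ with $H(P)\le\varepsilon n^d$. This path is open in the original configuration, except possibly for its two end vertices in the site model.*

*Proof.* Perform the first $m$ replacements of Section 2 on the lattice, labelling children with the same uniform points. Call the resulting path $P^n_m$. Each step takes place in a domain that is still unexplored. By Lemma 6 and induction, $P_m^n/n\to P_m$ in law for every fixed $m$.

By Proposition 4, for large $m$ the path $P_m$ has, with high probability, a finite open cover with $\sum r_i^d$ as small as we wish. In a coupling, this also covers $P^n_m/n$ for large $n$.

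Finally, every step after the first replaces part of an excursion of $\eta^n$ by another open path with the same endpoints. These steps declare nothing new to be open, because the left arc of a child is part of the current path. ∎

**Proposition 8.** *For every $\varepsilon>0$, with probability tending to $1$, any two vertices connected in $B_n$ are joined by an open path $P\subset B_n$ with $H(P)\le\varepsilon n^d$.*

*Proof.* Let $N(x,r)$ be the maximal number of vertex-disjoint open paths from $B(x,r)$ to $\partial B(x,2r)$. By RSW and BK, it has an exponential tail, uniformly in $x$ and $r$.

Divide $B_n$ by lattice lines into $k^2$ nearly equal rectangles. Cut an arbitrary simple open path at all its visits to these lines and to $\partial B_n$. The first and last pieces have $H\le C(n/k)^d$. Every other piece joins two boundary vertices of one rectangle and does not otherwise meet that boundary. All bounds below hold simultaneously for all paths.

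*Small pieces.* The grid is covered by $Ckn/r$ boxes $B(x,r)$. The number of pieces of diameter greater than $4r$ is at most $2\sum_xN(x,r)$, which has mean at most $Ckn/r$. Sum over dyadic $r$. The pieces of diameter at most $\delta n$ have total $H$ bounded by a random variable of mean at most
$$Ckn+Ck\delta^{d-1}n^d.$$
Also, the number of pieces of diameter greater than $\delta n$ is bounded by a tight random variable.

*Large pieces.* Let $\mathcal G(\theta)$ be the following event: for every grid rectangle $S$ and every $x\in\partial S$, at most one open cluster of $S\cap B(x,\theta^{1/4}n)$ meets both $B(x,\theta n)$ and $\partial B(x,\theta^{1/4}n)$. The half-plane three-arm bound gives, for large $n$,
$$\mathbb P(\mathcal G(\theta)^c)\le C_k\,\theta^{-1}\theta^{3/2}.$$
Take $\theta^{1/4}\ll\delta$ and work on $\mathcal G(\theta)\cap\mathcal G(\theta^8)$. Consider a piece of diameter greater than $\delta n$ in a rectangle $S$, with endpoints $u,v$.

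If $|u-v|\le\theta n$, then $u$ and $v$ are connected in $S\cap B(u,\theta^{1/4}n)$. This connection has $H\le C\theta^{d/4}n^d$.

Suppose instead that $|u-v|>\theta n$. Place deterministic marks along $\partial S$, with spacings between $\theta^8n/4$ and $\theta^8n/2$, at positions that converge after rescaling. Let $a,b$ be the two extreme marks strictly inside one of the boundary arcs between $u$ and $v$. Order them so that the subarc between them is the right arc of $(S,a,b)$.

The piece, together with the two short boundary arcs joining its ends to $a$ and $b$, is an open path for the boundary conditions of (H). The rightmost open path lies weakly to its right, so it meets the left arc only in those two short arcs. It therefore has an excursion from one short arc to the other.

Apply Lemma 7 to all of the boundedly many triples $(S,a,b)$. With probability tending to $1$, we get an open path in $S$ from $B(u,\theta^8n)$ to $B(v,\theta^8n)$ with $H\le\theta n^d$. By $\mathcal G(\theta^8)$, it is connected to $u$ and to $v$ inside boxes of radius $\theta^2n$.

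In both cases the piece can be replaced by an open path with $H\le C\theta^{d/4}n^d$. To finish, choose in turn $k$ large, $\delta$ small, $\theta$ small and $n$ large. ∎

## 6. From content to length

Fix $\zeta\in(d,2)$. In this section $|\cdot|$ is the sup norm. Write $X(B)$ for the largest diameter of an open cluster of the configuration restricted to a box $B$.

For $x\in B_n$ and an integer $1\le r\le n/2$, let $B^+(x,r)\subset B_n$ be a box of radius $2r$ containing $B(x,2r)\cap B_n$. It lies in $B(x,4r)$. Put
$$V(x,r)=\big(1+N(x,r)\big)\,X\big(B^+(x,r)\big).$$
If a connected open subgraph $\Gamma$ of $B_n$ is covered by such boxes $B(x_i,r_i)$, then
$$\operatorname{dist}_{B_n}(u,v)\le\sum_iV(x_i,r_i)\qquad\text{for all }u,v\in\Gamma,\tag{9}$$
where $\operatorname{dist}_{B_n}$ is the chemical distance within $B_n$.

Indeed, this is clear if $\Gamma$ lies in some $B(x_i,2r_i)$. Otherwise, the vertices of $\Gamma\cap B(x_i,r_i)$ lie in at most $N(x_i,r_i)$ clusters of $B^+(x_i,r_i)$. These clusters together contain every edge of $\Gamma$. Their union is connected, so its diameter is at most the sum of their diameters.

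**Lemma 9.** *There is $p>0$ with the following property. If $A\ge1$ and $\mathbb P(X_r>Ar^\zeta)\le p$ for all $r\le n$, then $\|X_n\|_{L^m}\le C_mAn^\zeta$ for every $m$. The constants $C_m$ do not depend on $A$ or $n$.*

*Proof.* Fix $\sigma\in(2-\zeta,1)$ and a large even integer $M$. We may assume that $n\ge M$ and that $m\ge2$ is an integer.

For each $k\ge0$ with $M^{k+1}\le n$, a *cell of level $k$* is a nonempty set $T=B_n\cap(x+[0,M^k)^2)$ with $x\in M^k\mathbb Z^2$. Choose a vertex $x_T\in T$ and set
$$\mathcal A_T=\{w\in B_n:\ 8M^k\le|w-x_T|\le M^{k+1}/2\}.$$
Cover $\mathcal A_T$ by at most $CM^2$ boxes of radius $M^k$ centred in $\mathcal A_T$. Call $T$ *good* if

1. at most one open cluster of $\mathcal A_T$ joins its inner and outer radii, and
2. each covering box has $V\le MA(2M^k)^\zeta$.

Failure of condition 1 gives four alternating arms up to the scale of $\operatorname{dist}(x_T,\partial B_n)$, and three alternating half-plane arms beyond that scale. Hence
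$$\mathbb P(T\text{ is bad})\le C/M+CM^2(p+e^{-cM})\le M^{-\sigma},$$
on choosing $M$ large and then $p$ small. From now on constants may depend on $M$.

For every $z\in T$, goodness of $T$ depends only on the configuration in the annulus $\{w:M^k<|w-z|\le M^{k+1}\}$.

*Counting bad chains.* For $T$ of level $k$ and $j\le k$, let $N_j(T)$ count the level-$j$ subcells of $T$ whose ancestors at levels $j+1,\dots,k$ are all bad. We claim that
$$\|N_j(T)\|_{L^m}\le C_mM^{(k-j)(2-\sigma)}.\tag{10}$$

Take $m$ subcells with reference points $z_1,\dots,z_m$. Let $t_i$ be $\min_{i'<i}|z_i-z_{i'}|$, truncated to lie in $[M^j,M^k]$, with $t_1=M^k$. For $z_i$, retain those levels $l>j$ for which $M^{l+1}\le t_i/4$ and $M^l$ is not within a factor $M^2$ of any distance $|z_i-z_{i'}|$, $i'\neq i$. This omits only $O(m)$ of the levels with $M^j<M^l\le t_i$.

All retained annuli are disjoint. To see this, let $i'<i$ and $t=|z_i-z_{i'}|$. The retained annuli of $z_i$ lie in $B(z_i,t/4)$. Those of $z_{i'}$ lie at distance at most $t/M$, or at least $M^2t$, from $z_{i'}$.

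So all $m$ subcells are counted with probability at most $C_m\prod_i(M^j/t_i)^\sigma$. Sum successively over $z_m,\dots,z_1$. Each sum is at most $C_mM^{(k-j)(2-\sigma)}$, which proves (10).

*Bounding a geodesic.* Consider a shortest open path in $B_n$ from $u$ to $v$. Call a level-$k$ cell *near* if $u$ or $v$ lies in $B(x_T,M^{k+1}/2)$, and *far* otherwise. Subcells of far cells are far.

If the geodesic meets a good far cell $T$, it crosses $\mathcal A_T$ before its first visit to $T$ and after its last visit. Both crossings lie in the unique crossing cluster. By (9) and condition 2, the geodesic has at most $CAM^{k\zeta}$ vertices in $T$.

Now let $T$ be any far cell of level $k$. Assign each vertex of $T$ to the largest good subcell of $T$ containing it, or to its level-$0$ cell if there is none. The geodesic has at most
$$Z(T)=CA\sum_{j\le k}M^{j\zeta}N_j(T)$$
vertices in $T$. By (10) and $2-\sigma<\zeta$, we have $\|Z(T)\|_{L^m}\le C_mAM^{k\zeta}$.

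The maximal far cells cover all but boundedly many vertices of $B_n$, and there are boundedly many of them at each level. Therefore
$$X_n\le C+C\sum_k\ \max_{T\text{ of level }k}Z(T).$$
There are at most $C(n/M^k)^2$ cells of level $k$, and $2/m<\zeta$. Hence
$$\|X_n\|_{L^m}\le C_mA\sum_k(n/M^k)^{2/m}M^{k\zeta}\le C_mAn^\zeta.\qquad∎$$

**Proof of Theorem 1.** By Lemma 9, it suffices to find $A$ such that $\mathbb P(X_n>An^\zeta)\le p$ for all $n$. We argue by induction, assuming this for all radii smaller than $n$.

Fix $m$ with $2/m<\zeta-d$. Lemma 9 and Cauchy–Schwarz give $\|V(x,r)\|_{L^m}\le CAr^\zeta$ for $r\le n/4$. Let $V^*$ be the maximum of $V(x,r)/r^d$ over powers of two $r\le n/4$ and centres $x\in r\mathbb Z^2\cap B_n$. Then
$$\mathbb EV^*\le CA\sum_r(n/r)^{2/m}r^{\zeta-d}\le CAn^{\zeta-d}.$$

For small $\varepsilon$, a subset of $B_n$ with $H\le\varepsilon n^d$ can be covered by boxes of this kind with $\sum r_i^d\le C\varepsilon n^d$. So on the event of Proposition 8, (9) gives $X_n\le C\varepsilon n^dV^*$. By Markov's inequality,
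$$\mathbb P(X_n>An^\zeta)\le C\varepsilon+\mathbb P(\text{the event of Proposition 8 fails}).$$

Neither term on the right depends on $A$. Choose $\varepsilon$ so that the first is at most $p/2$. Then choose $n_0$ so that the second is at most $p/2$ for $n>n_0$. Finally take $A=(2n_0+1)^2$, so that $X_n\le An^\zeta$ holds deterministically for $n\le n_0$. This closes the induction. ∎

**Proof of Corollary 2.** (a) On $\{0\leftrightarrow\partial B_n\}$ we have $S_n\le X_n$. This event has probability at least $c/n$. For $m'\ge m$,
$$\mathbb E[S_n^m\mid0\leftrightarrow\partial B_n]^{1/m}\le(Cn)^{1/m'}\|X_n\|_{L^{m'}}\le Cn^{\zeta+1/m'}.$$
Take $\zeta=1.2195$ and $m'\ge2000$. The shortest left–right crossing is also at most $X_n$, and it exists with probability bounded below. Letting $\zeta\downarrow d$ in this last bound gives $d_{\min}\le d$.

(b) By (1), $n^{2-1/9}\pi_3(n)=n^{11/9+o(1)}$. Since $11/9>1.22$, part (a) gives (2) with $\delta=1/9$.

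For the last claim, fix $k_0$ with $x,y\in B_{2^{k_0}}$. For $k\ge k_0$, let $\mathcal E_k$ be the event that $x$ and $y$ are connected in $B_{2^{k+1}}$ but not in $B_{2^k}$. On $\mathcal E_k$ there are four alternating arms from $B_{2^{k_0}}$ to $\partial B_{2^k}$, and $\operatorname{dist}_{\rm chem}(x,y)\le X_{2^{k+1}}$. Hölder's inequality, Theorem 1 and (1) give
$$\mathbb E\big[\operatorname{dist}_{\rm chem}(x,y)^{1.02};\,\mathcal E_k\big]\le C_m\,2^{\,k\,[\,1.02\cdot1.22-\frac54(1-1/m)+o(1)\,]}.$$
Since $1.02\cdot1.22=1.2444<5/4$, this is summable in $k$ when $m$ is large. ∎

## References

[AB] M. Aizenman, A. Burchard, Hölder regularity and dimension bounds for random curves, *Duke Math. J.* 99 (1999).

[AHS] M. Ang, N. Holden, X. Sun, Conformal welding of quantum disks, *Electron. J. Probab.* 28 (2023); arXiv:2009.08389.

[AK] T. Alberts, M. Kozdron, Intersection probabilities for a chordal SLE path and a semicircle, *Electron. Commun. Probab.* 13 (2008).

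[C] G. Cai, Monochromatic arm exponents for critical planar percolation, arXiv:2611.05101.

[CN1] F. Camia, C. Newman, Two-dimensional critical percolation: the full scaling limit, *Comm. Math. Phys.* 268 (2006).

[CN2] F. Camia, C. Newman, Critical percolation exploration path and SLE$_6$: a proof of convergence, *Probab. Theory Related Fields* 139 (2007).

[DHS1] M. Damron, J. Hanson, P. Sosoe, On the chemical distance in critical percolation II, arXiv:1601.03464.

[DHS2] M. Damron, J. Hanson, P. Sosoe, Strict inequality for the chemical distance exponent in two-dimensional critical percolation, *Comm. Pure Appl. Math.* 74 (2021).

[DMMY] I. Đanković, M. Markering, J. Miller, Y. Yuan, The scaling limit of random walk and the intrinsic metric on planar critical percolation, arXiv:2604.14122.

[DS] B. Duplantier, S. Sheffield, Liouville quantum gravity and KPZ, *Invent. Math.* 185 (2011).

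[MS] J. Miller, S. Sheffield, Imaginary geometry I: interacting SLEs, *Probab. Theory Related Fields* 164 (2016).

[MZ] G. Morrow, Y. Zhang, The sizes of the pioneering, lowest crossing and pivotal sites in critical percolation on the triangular lattice, *Ann. Appl. Probab.* 15 (2005).

[N] P. Nolin, Near-critical percolation in two dimensions, *Electron. J. Probab.* 13 (2008).

[NQSZ] P. Nolin, W. Qian, X. Sun, Z. Zhuang, Backbone exponent for two-dimensional percolation, arXiv:2309.05050.

[O] OpenAI, Square-lattice FK interfaces and nested loops for $1\le q<4$, preprint (September 2026), github.com/openai/math.

[RV] R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, *Probab. Surv.* 11 (2014).

[S] S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, *C. R. Acad. Sci. Paris* 333 (2001).

[SR] P. Sosoe, L. Reeves, An estimate for the radial chemical distance in 2d critical percolation clusters, arXiv:2001.07872.

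[SS] O. Schramm, S. Smirnov, On the scaling limits of planar percolation, with an appendix by C. Garban, *Ann. Probab.* 39 (2011).

[SW] S. Smirnov, W. Werner, Critical exponents for two-dimensional percolation, *Math. Res. Lett.* 8 (2001).

[ZYDZ] Z. Zhou, J. Yang, Y. Deng, R. Ziff, Shortest-path fractal dimension for percolation in two and three dimensions, *Phys. Rev. E* 86 (2012), 061101.
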